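\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Expanding solitons with nonnegative scalar curvature]
{Classification of three-dimensional gradient Expanding Ricci Solitons with nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that complete 3-dimensional gradient expanding Ricci solitons with $R\ge 0$ have nonnegative sectional curvature and correspond bijectively to Alexandrov 2-spheres of curvature at least $1$. We also prove that, in every dimension, a nonnegatively curved gradient expanding soliton is determined by its asymptotic cone, and that 4-dimensional ones with $Ric\ge 0$ satisfy $|Rm|\le CR$.
\end{abstract}

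\maketitle

\section{The results}

By a {\it gradient expanding Ricci soliton} $(M^n,g_{ij},f)$ we mean a complete connected Riemannian manifold, together with a smooth {\it potential function} $f$, such that
$$R_{ij}+\nabla_i\nabla_jf=-\tfrac12 g_{ij}. \eqno(1.1)$$
Two solitons are called isometric if some isometry matches their potentials up to a constant. Expanding solitons generate the self-similar Ricci flows that come out of cones. They model both the long time behavior of the flow and the smoothing of singular initial data, and one would like to know all of them, at least in low dimensions.

In dimension $n=3$, shrinking and steady solitons have nonnegative sectional curvature by a theorem of B.-L. Chen \cite{BChen}, and their study starts from this fact. Expanding solitons may be negatively curved, as some of Bryant's rotationally symmetric examples \cite{Bryant} are. Chan-Ma-Zhang \cite{CMZ} asked under which condition a 3-dimensional expanding soliton has nonnegative curvature. They proved that it does if $-o(r^{-2})\le R\le o(r^{-1})$ at infinity, where $r$ is the distance from a point. The obvious necessary condition is $R\ge0$. As far as we know, it has been open whether this is also sufficient, even when the curvature is bounded.

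For nonnegatively curved expanding solitons, the natural invariant is the asymptotic cone $C(Y)$, or equivalently its {\it link} $Y$. Schulze-Simon \cite{SS} produced an expanding soliton out of the asymptotic cone of any manifold with bounded nonnegative curvature operator and Euclidean volume growth. Chodosh \cite{Cho} proved uniqueness under positive sectional curvature and $C^2$ convergence to a round cone. Deruelle \cite{Der} proved existence and uniqueness among solitons with positive curvature operator which are smoothly asymptotic to a smooth cone. In general, however, the link is only an Alexandrov space, and these uniqueness theorems do not apply. See \cite{DSS} for stability of the Ricci flow from nonsmooth data which are Reifenberg and locally bi-Lipschitz to Euclidean space.

In dimension $n=4$, Cao-Liu \cite{CaoLiu} studied whether the scalar curvature controls the curvature tensor of an expanding soliton with $Ric\ge0$; see also the survey \cite{Cao}. They obtained $|Rm|\le C_aR^a$ for each $0<a<1$, and reached $a=1$ when $R$ decays at most polynomially. Further estimates under quadratic decay of the Ricci curvature are due to Chan-Hsiao \cite{CH}.

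Our starting point is the method that Cao-Cui \cite{CaoCui}, following Munteanu-Wang \cite{MW}, used for 4-dimensional steady solitons. Up to an error $|\nabla Ric|/|\nabla f|$, the curvature tensor of a soliton is an algebraic curvature tensor in one dimension less, and the error can be absorbed when the curvature is compared with $R$ by the maximum principle. On an expanding soliton, the zeroth order term of the curvature equations has the wrong sign for this argument. We replace the pointwise maximum principle by a Liouville theorem in which the error is estimated in an integral sense. It requires no decay of the curvature and no properness of $f$. We prove the following.

\begin{theorem}
Let $(M^3,g_{ij},f)$ be a complete gradient expanding Ricci soliton with $R\ge0$. Then its sectional curvature is nonnegative and bounded, and $M^3$ is diffeomorphic to $\mathbb R^3$. Moreover, taking the link is a bijection from the isometry classes of such solitons onto the isometry classes of Alexandrov surfaces of curvature $\ge1$ which are homeomorphic to $S^2$.
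\end{theorem}

The second assertion comes from a result valid in all dimensions. Let $\mathcal A^m$ be the set of isometry classes of Gromov-Hausdorff limits of smooth metrics on $S^m$ with curvature operator $\ge1$ and volume bounded away from zero.

\begin{theorem}
Let $n\ge3$. Two complete $n$-dimensional gradient expanding Ricci solitons with nonnegative sectional curvature and isometric links are isometric. Taking the link is a bijection from the isometry classes of those with nonnegative curvature operator onto $\mathcal A^{n-1}$.
\end{theorem}

\begin{theorem}
Let $(M^4,g_{ij},f)$ be a complete gradient expanding Ricci soliton with $Ric\ge0$. Then, for some constant $C>0$,
$$|Rm|\le CR\quad\mbox{on } M^4.$$
If the sectional curvature is nonnegative, then so is the curvature operator.
\end{theorem}

\begin{remark}
The first assertion of Theorem 1.1 is false in dimension four: the K\"ahler expanding solitons of \cite{FIK} have $R>0$ and Ricci curvature of mixed sign (see \cite{CMZ}).
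\end{remark}

\begin{remark}
The existence part of Theorem 1.2 is a limiting argument based on \cite{Der, SS}; the new part is uniqueness. Its proof uses the observation of Lee-Tam \cite{LT} that the harmonic map heat flow between Ricci flows preserves $1$-Lipschitz maps when the target is nonnegatively curved.
\end{remark}

\section{Preliminaries}

This section fixes notation and gathers the known facts that we shall use. We write $Rm$, $Ric$ and $R$ for the curvature tensor, the Ricci tensor and the scalar curvature, and $r$ for the distance from a base point. We set
$$F=-f,\qquad \Delta_f=\Delta-\nabla f\cdot\nabla,\qquad L=\Delta_f+1.$$
Constants $C$ may depend on the soliton. A complete metric has {\it bounded geometry} if $Rm$ and each of its covariant derivatives are bounded and the injectivity radius is positive.

\begin{lemma}{\bf (Hamilton \cite{Ha})}
On a gradient expanding soliton, after adding a constant to $f$,
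$$R+|\nabla F|^2=F,\qquad \Delta_fF=F+\frac n2,\qquad \nabla R=-2Ric(\nabla F). \eqno(2.1)$$
\end{lemma}

This normalization of $f$ is in force from now on. If $R\ge0$, then $|\nabla F|^2\le F$, and so
$$0\le R\le F\le C(1+r^2). \eqno(2.2)$$

The evolution equations of the curvature take the following form; see, e.g., \cite[Section 2]{Cao}.

\begin{lemma}
On a gradient expanding soliton,
$$LR=-2|Ric|^2,\qquad LR_{ik}=-2R_{ijkl}R_{jl}. \eqno(2.3)$$
Moreover, wherever $Rm\ne0$,
$$L|Rm|\ge-c|Rm|^2,\qquad L|Ric|^2\ge2|\nabla Ric|^2-(1+4|Rm|)|Ric|^2, \eqno(2.4)$$
where $c$ depends only on $n$.
\end{lemma}

When $n=3$, let $a\le b\le c$ be the eigenvalues of the curvature operator, normalized so that $S:=a+b+c=R/2$. Put
$$q=a^2+b^2+c^2+ab+bc+ca\ \ge\ \tfrac12(a^2+b^2+c^2).$$
Hamilton's equation for the curvature operator \cite{Ha} gives
$$La\le-2(a^2+bc),\qquad LS=-2q. \eqno(2.5)$$
The inequality holds in the barrier sense, and hence in the sense of distributions.

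\begin{lemma}{\bf (Munteanu-Wang \cite{MW})}
At a point of a gradient Ricci soliton where $\nabla F\ne0$, let $\nu=\nabla F/|\nabla F|$. Then
$$|Rm(\cdot,\cdot,\cdot,\nu)|\le 2\,\frac{|\nabla Ric|}{|\nabla F|}. \eqno(2.6)$$
If $n=4$, there is a universal constant $A_0$ such that
$$|Rm|\le A_0\Big(|Ric|+\frac{|\nabla Ric|}{|\nabla F|}\Big). \eqno(2.7)$$
\end{lemma}

For this form of the estimate, see \cite[Lemma 2.5]{Cao}. We also need the weighted Laplacian comparison.

\begin{lemma}{\bf (Wei-Wylie \cite{WW})}
On a gradient expanding soliton, $\Delta_fr\le C+r/2$ on $\{r\ge1\}$, in the barrier sense and in the sense of distributions.
\end{lemma}

Next, suppose that $Ric\ge0$. Then $\nabla^2F\ge g/2$, so $F$ is proper and has exactly one critical point $p$, which we take as the base point. By Morse theory, $M$ is diffeomorphic to $\mathbb R^n$ and the regular level sets of $F$ are diffeomorphic to $S^{n-1}$. By (2.1), $R$ is nonincreasing along the integral curves of $\nabla F$, and $|\nabla\sqrt F|\le1/2$. Therefore
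$$0\le R\le R(p),\qquad r\le2\sqrt F\le r+2\sqrt{R(p)}. \eqno(2.8)$$

\begin{proposition}
Let $(M^n,g_{ij},f)$, $n\ge3$, be a gradient expanding soliton with nonnegative sectional curvature. Then it has bounded geometry, and $(M,tg,p)$ converges in the pointed Gromov-Hausdorff sense, as $t\to0$, to a metric cone $C(Y)$ based at its vertex. The link $Y$ is an Alexandrov space of curvature $\ge1$ homeomorphic to $S^{n-1}$. If $n\le4$, or if the curvature operator is nonnegative, then $Y\in\mathcal A^{n-1}$.
\end{proposition}

\begin{proof}
Let $\rho=2\sqrt F$, and identify the regular level sets with $\Sigma=S^{n-1}$ along the integral curves of $\nabla F$. On $M\setminus\{p\}$,
$$g=(1-R/F)^{-1}d\rho^2+\rho^2h_\rho$$
for a family of metrics $h_\rho$ on $\Sigma$. The second fundamental form of a level set is $\nabla^2F/|\nabla F|\ge g/\rho$. It follows that $\partial_\rho h_\rho\ge0$ and, by the Gauss equation, that $h_\rho$ has sectional curvature $\ge1$. Its curvature operator is $\ge1$ if that of $g$ is nonnegative. The same is true if $\dim\Sigma\le3$, since every 2-form is then decomposable.

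The distance functions of $h_\rho$ increase to a metric $d_Y\le\pi$ on $\Sigma$. By the Bishop-Gromov theorem for $h_\rho$, the space $Y=(\Sigma,d_Y)$ is totally bounded. A finite $\epsilon$-net for $d_Y$ is an $\epsilon$-net for each $h_\rho$, so the convergence is uniform. Hence $Y$ is homeomorphic to $\Sigma$ and is the Gromov-Hausdorff limit of $(\Sigma,h_\rho)$. As the volume of $h_\rho$ is nondecreasing, $Y$ has the stated properties.

For large $\rho_0\le\rho\le\rho_1$ we have
$$d\rho^2+\rho^2h_{\rho_0}\le g\le(1+C\rho_0^{-2})(d\rho^2+\rho^2h_{\rho_1}).$$
Rescaling and then letting $\rho_0\to\infty$ shows that $(M,tg,p)\to C(Y)$. The first inequality also gives Euclidean volume growth. Bounded geometry now follows from (2.8), Shi's estimates, the Bishop-Gromov theorem and the Cheeger-Gromov-Taylor estimate.
\end{proof}

In the situation of Proposition 2.1, let $\phi_s$ be the flow of $\nabla F$, and define for $t>0$
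$$g(t)=t\,\phi_{-\log t}^*g,\qquad U(\cdot,t)=t\,F\circ\phi_{-\log t}.$$
Then $g(t)$ is a Ricci flow with $|\nabla^jRm|\le C_jt^{-1-j/2}$, and
$$(\partial_t-\Delta)U=-\frac n2,\qquad \nabla^2U=\frac12g(t)+tRic\ge0. \eqno(2.9)$$
Let $d_t$ be the distance function of $g(t)$. By Hamilton's distance distortion estimate \cite[Section 17]{Ha}, $d_t\le d_s\le d_t+C\sqrt t$ for $s\le t$. So $d_t$ converges uniformly, as $t\to0$, to a proper metric $d_0$ which induces the topology of $M$. Together with (2.8), this gives
$$d_t\le d_0\le d_t+C\sqrt t,\qquad \big|2\sqrt{U(\cdot,t)}-d_0(p,\cdot)\big|\le C\sqrt t, \eqno(2.10)$$
where $C$ depends only on $n$ and an upper bound for $R(p)$. In particular, $(M,d_0,p)$ is isometric to $C(Y)$ based at its vertex.

\section{3D gradient expanding solitons with nonnegative scalar curvature}

We begin with a mean value inequality, which holds in every dimension. Let $P_s=e^{s\Delta_f}$ be the minimal heat semigroup of $\Delta_f$. It is the increasing limit of the Dirichlet semigroups $P^\Omega_s$ of smooth bounded domains $\Omega$.

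\begin{lemma}
Let $\phi$ be a locally Lipschitz function of polynomial growth on a gradient expanding soliton. Suppose that $L\phi\ge\psi$ in the sense of distributions, where $\psi\ge0$ is continuous. Then, for all $s>0$,
$$\phi+\int_0^se^\sigma P_\sigma\psi\,d\sigma\le e^sP_s\phi. \eqno(3.1)$$
\end{lemma}

\begin{proof}
Let $\Lambda=(1+r^2)^k$, with $k$ so large that $|\phi|=o(\Lambda)$ at infinity. By Lemma 2.4, $L\Lambda\le C\Lambda$ in the sense of distributions. Comparison on bounded domains gives $e^sP_s\Lambda\le e^{Cs}\Lambda$.

For $\epsilon>0$, put $\phi_\epsilon=\phi-\epsilon\Lambda$ and $\psi_\epsilon=\psi-C\epsilon\Lambda$. If $\Omega$ is large, then $\phi_\epsilon\le0$ on $\partial\Omega$. Also $\phi_\epsilon$ is a stationary subsolution of $\partial_su=Lu-\psi_\epsilon$. Comparing it with the solution that has initial value $\phi_\epsilon$ and boundary value $0$, we find
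$$\phi_\epsilon\le e^sP^\Omega_s\phi_\epsilon-\int_0^se^\sigma P^\Omega_\sigma\psi_\epsilon\,d\sigma.$$
Now let $\Omega$ exhaust $M$, using monotone convergence for $\psi$ and dominated convergence for the other terms, and then let $\epsilon\to0$.
\end{proof}

The error term in Lemma 2.3 will be measured by
$$J=|Ric|^2+\frac{|\nabla Ric|^2}{(1+|Ric|^2)^{3/2}}.$$

\begin{proposition}
Let $(M^n,g_{ij},f)$, $n\ge3$, be a gradient expanding soliton with $R\ge0$ and $|Rm|\le C(1+R)$. Let $w\ge0$ be a locally Lipschitz function of polynomial growth such that $Lw\ge0$ in the sense of distributions and
$$w\le C\Big(J+\sqrt{\frac J{1+F}}\Big). \eqno(3.2)$$
Then $w\equiv0$.
\end{proposition}

\begin{proof}
Fix $x\in M$. By (2.2), the curvature has polynomial growth. Applying Lemma 3.1 to $\phi=-R$ and using (2.3), we get
$$2\int_0^\infty e^sP_s|Ric|^2(x)\,ds\le R(x). \eqno(3.3)$$

Let $m=\sqrt{1+|Ric|^2}$. Since $|Rm|\le Cm$, equation (2.3) yields
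$$\Delta_fm=\frac{\langle Ric,\Delta_fRic\rangle+|\nabla Ric|^2}{m}-\frac{|\langle Ric,\nabla Ric\rangle|^2}{m^3}\ge\frac{|\nabla Ric|^2}{m^3}-C|Ric|^2.$$
So, for a large constant $A$, the function $\phi=m-1-AR$ satisfies $L\phi\ge J$ and $\phi\le|Ric|^2$. By Lemma 3.1,
$$\phi(x)+\int_0^se^\sigma P_\sigma J(x)\,d\sigma\le e^sP_s|Ric|^2(x).$$
By (3.3), the right side tends to $0$ along some sequence $s\to\infty$. Hence $E(s):=e^sP_sJ(x)$ satisfies
$$\int_0^\infty E(s)\,ds<\infty. \eqno(3.4)$$

Next, for $v\ge0$ define
$$\Theta(v)=\int_0^1e^{-v\xi}(1-\xi)^{\frac n2-2}\,d\xi.$$
As $n\ge3$, this function is bounded, smooth and convex, and $\Theta(v)\ge C^{-1}(1+v)^{-1}$. Moreover,
$$v\Theta''+\Big(v+\frac n2\Big)\Theta'+\Theta=\int_0^1\frac d{d\xi}\Big(e^{-v\xi}\xi(1-\xi)^{\frac n2-1}\Big)d\xi=0.$$
Thus (2.1) gives $L(\Theta(F))=-R\,\Theta''(F)\le0$. By Lemma 3.1 applied to $-\Theta(F)$,
$$e^sP_s\big((1+F)^{-1}\big)(x)\le C\quad\mbox{for all }s>0. \eqno(3.5)$$

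Finally, we apply Lemma 3.1 to $w$. By (3.2), (3.5) and the Cauchy-Schwarz inequality,
$$w(x)\le e^sP_sw(x)\le C\big(E(s)+\sqrt{E(s)}\big).$$
By (3.4), $\liminf_{s\to\infty}E(s)=0$. So $w(x)=0$.
\end{proof}

We return to dimension three, with the notation of (2.5), and verify the hypotheses of Proposition 3.1.

\begin{lemma}
Let $(M^3,g_{ij},f)$ be a gradient expanding soliton with $R\ge0$. Then $|Rm|\le C(1+R)$, and the function $\max\{-a,0\}$ satisfies (3.2).
\end{lemma}

\begin{proof}
Let $u=-a-2S$. Since $bc\ge-q$, (2.5) gives
$$Lu\ge2(a^2+bc+2q)\ge2q\ge a^2. \eqno(3.6)$$
Where $u>0$ we have $u\le-a$, and hence $\Delta_fu\ge u^2-u$.

We now cut off by the distance function, as in \cite[Section 4]{CaoCui}. Let $\varphi=\eta(r/D)$ with $D\ge1$, where $\eta$ is smooth and nonincreasing, $\eta=1$ on $[0,1]$, and $\eta=0$ on $[2,\infty)$. By Lemma 2.4, $|\nabla\varphi|\le C$ and $\Delta_f\varphi\ge-C$, with $C$ independent of $D$. At a positive maximum of $G=\varphi^2u$, using barriers for $u$ and $r$, we obtain
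$$0\ge\varphi^2\Delta_fu+u\Delta_f\varphi^2-8u|\nabla\varphi|^2\ge u(G-C).$$
Letting $D\to\infty$ gives $u\le C$. Thus $-C-2S\le a\le c\le S-2a$, which proves the first claim.

For the second claim, recall that $|Rm|\le C|Ric|$ in dimension three. This gives (3.2) wherever $|Ric|\ge1$ or $F\le4$. At the remaining points, $R<2<F/2$, so $|\nabla F|^2\ge F/2$. Take an orthonormal frame with $e_3=\nabla F/|\nabla F|$, and set $\epsilon=|\nabla Ric|/|\nabla F|$. By (2.6), every entry of the curvature operator is at most $C\epsilon$ in absolute value, except possibly the sectional curvature $K_{12}$. This one satisfies $K_{12}\ge R/2-C\epsilon\ge-C\epsilon$. Hence
$$-a\le C\epsilon\le C\sqrt{J/(1+F)},$$
as required.
\end{proof}

We can now prove the curvature statement of Theorem 1.1. The pinching constant is improved step by step, in the manner of \cite{BChen}.

\begin{theorem}
Let $(M^3,g_{ij},f)$ be a complete gradient expanding soliton with $R\ge0$. Then it has nonnegative sectional curvature.
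\end{theorem}

\begin{proof}
For $\theta\ge0$, let $w_\theta=\max\{-a-\theta S,0\}$. By Lemma 3.2 and (2.2), $w_\theta$ has polynomial growth and satisfies (3.2). So Proposition 3.1 shows that $w_\theta\equiv0$ as soon as $Lw_\theta\ge0$ on $\{w_\theta>0\}$. By (3.6), this is the case for $\theta=2$.

Let $\theta_0\in[0,2]$ be the least number with $w_{\theta_0}\equiv0$, and suppose that $\theta_0>0$. Take $\theta\in(\theta_0/2,\theta_0)$. On $\{w_\theta>0\}$ we have $S>0$ and $\theta<-a/S\le\theta_0$. Expanding both sides verifies the identity
$$S(a^2+bc)-aq=b^2(c-a)+c^2(b-a).$$
Its right side is positive when $a<0<S$. Moreover, the triples $a\le b\le c$ with $S=1$ and $\theta_0/2\le-a\le\theta_0$ form a compact set. Hence there is $\delta>0$, depending only on $\theta_0$, such that
$$a^2+bc-\frac aS\,q\ge\delta q\quad\mbox{on }\{w_\theta>0\}.$$
By (2.5), on this set
$$Lw_\theta\ge2(a^2+bc+\theta q)\ge2\big(\delta-(\theta_0-\theta)\big)q.$$
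If $\theta_0-\theta\le\delta$, we conclude that $w_\theta\equiv0$, contrary to the choice of $\theta_0$. Therefore $\theta_0=0$, that is, $a\ge0$.
\end{proof}

\section{The proofs of Theorems 1.1 and 1.2}

To prove uniqueness, we construct a $1$-Lipschitz surjection from either soliton onto the other which does not decrease $F$, and then compare volumes. In this section $\|d\Phi\|$ is the operator norm, and a tilde refers to the target. The first lemma is a noncompact version of the observation of Lee-Tam \cite{LT}; we include its proof.

\begin{lemma}
Let $(M^n,g(t))$ and $(N^n,\tilde g(t))$, $0\le t\le1$, be Ricci flows of uniformly bounded geometry, and assume that $\tilde g(t)$ has nonnegative sectional curvature. Let $\Phi_0:M\to N$ be smooth, with $\|d\Phi_0\|\le1$ and each $\nabla^jd\Phi_0$ bounded. Then the harmonic map heat flow
$$\partial_t\Phi=\Delta_{g(t),\tilde g(t)}\Phi,\qquad \Phi(\cdot,0)=\Phi_0,$$
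has a solution on $[0,1]$ with $\|d\Phi\|\le1$. If both flows satisfy $t|Rm|+t^{3/2}|\nabla Rm|\le K$, then
$$|\nabla d\Phi|\le C(n,K)\,t^{-1/2}. \eqno(4.1)$$
\end{lemma}

\begin{proof}
Writing $\Phi=\exp_{\Phi_0}V$ turns the equation into a semilinear parabolic system whose coefficients are bounded with all derivatives. So a solution with bounded derivatives exists for a short time, and it can be continued as long as $d\Phi$ stays bounded.

Let $\Phi_i=d\Phi(e_i)$ and $H=\Phi^*\tilde g(t)$. The Bochner formula gives
\begin{align*}
(\partial_t-\Delta)H_{ij}&+R_{ik}H_{kj}+R_{jk}H_{ki}\\
&=-2\langle\nabla_k\Phi_i,\nabla_k\Phi_j\rangle+2\langle\tilde R(\Phi_i,\Phi_k)\Phi_k,\Phi_j\rangle-2\widetilde{Ric}(\Phi_i,\Phi_j).
\end{align*}
The left side is the heat operator applied to $H$ in an evolving orthonormal frame. At a given point, choose orthonormal frames with $\Phi_k=\sqrt{\lambda_k}\,\tilde e_k$, where $\lambda=\lambda_1$ is the largest eigenvalue of $H$. Since the sectional curvatures $\tilde K_{1k}$ are nonnegative,
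$$(\partial_t-\Delta)\lambda\le2\lambda\sum_{k\ge2}(\lambda_k-1)\tilde K_{1k}\le2\lambda(\lambda-1)\widetilde{Ric}(\tilde e_1,\tilde e_1)$$
in the barrier sense. On each compact interval of existence, the right side is at most $C(\lambda-1)$ where $\lambda>1$. The maximum principle for bounded functions gives $\lambda\le1$. Hence the solution exists on $[0,1]$.

To prove (4.1), rescale $[t/2,t]$ to $[1,2]$. On this interval the Bochner formulas and $\|d\Phi\|\le1$ give
$$(\partial_t-\Delta)|d\Phi|^2\le-2|\nabla d\Phi|^2+C,\qquad(\partial_t-\Delta)|\nabla d\Phi|^2\le C(|\nabla d\Phi|^2+1),$$
with $C=C(n,K)$. It remains to apply the maximum principle to $(t-1)|\nabla d\Phi|^2+A|d\Phi|^2$, with $A=A(n,K)$ large.
\end{proof}

The initial map will come from a variant of the center of mass construction \cite{Ka}. It is important that $\epsilon$ below does not depend on $M$.

\begin{lemma}
Given $n$, a manifold $(N,\tilde g)$ of bounded geometry, and $\delta>0$, there is $\epsilon>0$ with the following property. Let $(M^n,g)$ have bounded geometry and $Ric\ge0$, and let $\iota:M\to N$ be a continuous map with
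$$\tilde d(\iota x,\iota x')\le d(x,x')+\epsilon\quad\mbox{for all }x,x'\in M.$$
Then there is a smooth map $\Phi:M\to N$ such that $\|d\Phi\|\le1+\delta$, $\tilde d(\Phi,\iota)\le\delta$, and each $\nabla^jd\Phi$ is bounded.
\end{lemma}

\begin{proof}
Fix a small $\gamma>0$. Choose $r_1$, less than the injectivity radius of $N$, such that $\|d\exp_y^{-1}\|\le1+\gamma$ on $B(y,r_1)$ for all $y\in N$. Let $\chi$ be a smooth function supported in $[0,r_1)$, with $\chi=1$ near $0$ and $-1\le s\chi'(s)\le0$. The map $\xi\mapsto\chi(|\xi|)\xi$ is $1$-Lipschitz. Therefore
$$V(y,z)=\chi(\tilde d(y,z))\exp_y^{-1}z\in T_yN$$
is $(1+\gamma)$-Lipschitz in $z$. It is also bounded with all derivatives. Let $k_\sigma$ be the heat kernel of $(M,g)$, and set
$$W(x,y)=\int_MV(y,\iota x')\,k_\sigma(x,x')\,dx'.$$

Since $Ric\ge0$, we have $\int k_\sigma(x,\cdot)=1$ and $\int d^2(x,\cdot)k_\sigma(x,\cdot)\le2n\sigma$. Hence
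$$\|W(x,\cdot)-V(\cdot,\iota x)\|_{C^1(N)}\le C(\sqrt\sigma+\epsilon),$$
with $C$ independent of $M$. On a ball about $\iota x$ of a fixed small radius, $V(\cdot,\iota x)=-\frac12\nabla\tilde d^2(\cdot,\iota x)$. This vector field vanishes only at $\iota x$, where its derivative is $-I$. So, if $\sigma$ and $\epsilon$ are small, $W(x,\cdot)$ has exactly one zero $\Phi(x)$ in that ball. This zero satisfies
$$\tilde d(\Phi(x),\iota x)\le C(\sqrt\sigma+\epsilon)\le\delta,\qquad\|\nabla_yW(x,\Phi(x))+I\|\le\gamma.$$
Fix such a $\sigma$. By the implicit function theorem and interior estimates for the heat equation on $M$, the map $\Phi$ is smooth and each $\nabla^jd\Phi$ is bounded.

It remains to estimate $\nabla_xW$. For a unit vector $e\in T_yN$, let
$$u(x)=\langle V(y,\iota x),e\rangle,\qquad \bar u(x)=\inf_{x'}\big(u(x')+(1+\gamma)d(x,x')\big).$$
Then $\bar u$ is $(1+\gamma)$-Lipschitz and $|u-\bar u|\le(1+\gamma)\epsilon$. When $Ric\ge0$, the heat semigroup does not increase Lipschitz constants, and $|\nabla e^{\sigma\Delta}h|\le\sigma^{-1/2}\sup|h|$; see \cite{BGL}. It follows that $\|\nabla_xW\|\le(1+\gamma)(1+\epsilon\sigma^{-1/2})$, and hence
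$$\|d\Phi\|\le\frac{1+\gamma}{1-\gamma}\,(1+\epsilon\sigma^{-1/2}).$$
This is at most $1+\delta$ if $\gamma$ was chosen small enough and $\epsilon\le\gamma\sqrt\sigma$.
\end{proof}

\begin{proposition}
Let $(M^n,g_{ij},f)$ and $(N^n,\tilde g_{ij},\tilde f)$ be gradient expanding solitons with nonnegative sectional curvature and isometric links. Then there is a surjective $C^1$ map $\Phi:M\to N$ such that
$$\|d\Phi\|\le1\qquad\mbox{and}\qquad\tilde F\circ\Phi\ge F.$$
\end{proposition}

\begin{proof}
We use the notation of (2.9) and (2.10). By assumption there is a pointed isometry $\iota:(M,d_0,p)\to(N,\tilde d_0,\tilde p)$. It is a homeomorphism of the manifolds. By (2.10), for all $s,\tau>0$,
$$\tilde d_\tau(\iota x,\iota x')\le d_s(x,x')+C\sqrt s.$$
For each integer $k\ge1$, choose $\delta_k\in(0,1/k)$ less than the injectivity radius of $\tilde g(1/k)$. If $s_k\in(0,1/k)$ is small enough, Lemma 4.2 provides a $(1+\delta_k)$-Lipschitz map $(M,g(s_k))\to(N,\tilde g(1/k))$ within distance $\delta_k$ of $\iota$. With $\mu_k=(1+\delta_k)^2$, set
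\begin{align*}
g_k(t)&=\mu_k\,g(s_k+t/\mu_k),& U_k(\cdot,t)&=\mu_k\,U(\cdot,s_k+t/\mu_k),\\
\tilde g_k(t)&=\tilde g(1/k+t),& \tilde U_k(\cdot,t)&=\tilde U(\cdot,1/k+t).
\end{align*}
Then $g_k(t)$ and $\tilde g_k(t)$ are Ricci flows, and our map is $1$-Lipschitz from $g_k(0)$ to $\tilde g_k(0)$. Let $\Phi_k(\cdot,t)$, $0\le t\le1$, be its evolution given by Lemma 4.1. The constant $K$ there is independent of $k$.

By (4.1), $|\partial_t\Phi_k|\le Ct^{-1/2}$. As $\tilde g_k(t)$ is nonincreasing in $t$, and $\tilde g_k(1)$ is uniformly equivalent to $\tilde g$, we obtain
$$\tilde d_1(\Phi_k(x,t),\iota x)\le C\quad\mbox{for all }x,t,k. \eqno(4.2)$$
The map $\Phi_k(\cdot,0)$ is properly homotopic to $\iota$ along short geodesics, and the homotopy $\Phi_k$ is proper by (4.2). So $\Phi_k(\cdot,1)$ has degree $\pm1$ and is surjective. By (4.1) and (4.2), a subsequence of $\Phi_k(\cdot,1)$ converges in $C^1_{loc}$ to a map $\Phi:(M,g)\to(N,\tilde g)$ with $\|d\Phi\|\le1$. By (4.2), the preimages of any given point stay in a compact set. Hence $\Phi$ is surjective.

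We now compare the potentials. By (2.9), the function $\tilde U_k$ is convex, and both $U_k$ and $\tilde U_k$ solve $(\partial_t-\Delta)u=-n/2$. Since $\|d\Phi_k\|\le1$,
$$(\partial_t-\Delta)(\tilde U_k\circ\Phi_k)=(\partial_t\tilde U_k)\circ\Phi_k-{\rm tr}\big(\Phi_k^*\nabla^2\tilde U_k\big)\ge\big(\partial_t\tilde U_k-\tilde\Delta\tilde U_k\big)\circ\Phi_k=-\frac n2.$$
At $t=0$, (2.10) and the choice of the initial map give
$$\sqrt{\tilde U_k\circ\Phi_k}\ge\sqrt{U_k/\mu_k}-Ck^{-1/2}.$$
Hence there are positive numbers $\eta_k\to0$ such that
$$Z_k=\tilde U_k\circ\Phi_k-(1-\eta_k)U_k+\eta_k\Big(1+\frac{nt}2\Big)$$
is nonnegative at $t=0$. The function $Z_k$ has at most quadratic growth, and $(\partial_t-\Delta)Z_k\ge0$ on a Ricci flow of bounded geometry. By the maximum principle, $Z_k(\cdot,1)\ge0$. Letting $k\to\infty$ gives $\tilde F\circ\Phi\ge F$.
\end{proof}

\begin{theorem}
Two gradient expanding solitons as in Proposition 4.1 are isometric.
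\end{theorem}

\begin{proof}
Let $\Phi$ be as in Proposition 4.1, and set $D(t)=\{F\le t\}$ and $\tilde D(t)=\{\tilde F\le t\}$. These sets are compact. Since $\Phi$ is onto and $\tilde F\circ\Phi\ge F$, we have $\tilde D(t)\subset\Phi(D(t))$. By the area formula,
$${\rm Vol}\,\tilde D(t)\le\int_{D(t)}|\det d\Phi|\le{\rm Vol}\,D(t).$$
Exchanging the two solitons shows that equality holds for all $t$. So $|\det d\Phi|=1$ everywhere, and $\Phi$ is a local isometry because $\|d\Phi\|\le1$. As $M$ is complete and $N$ is simply connected, $\Phi$ is an isometry. Finally, the set $\{F<t<\tilde F\circ\Phi\}$ is open and has volume zero for every $t$. Hence $\tilde F\circ\Phi=F$.
\end{proof}

For existence we use two known results. By Deruelle \cite[Theorem 1.3]{Der}, every smooth metric $h$ on $S^{n-1}$ with curvature operator $>1$ admits a gradient expanding soliton with nonnegative curvature operator which is smoothly asymptotic to $C(S^{n-1},h)$. By Perelman \cite[Corollary 11.6]{P1} (see also \cite{SS}), a complete Ricci flow on $(0,T]$ with nonnegative curvature operator, whose time slices have asymptotic volume ratio at least $\kappa>0$, satisfies $R\le C(n,\kappa)/t$.

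\begin{proof}[Proof of Theorem 1.2]
By Proposition 2.1 and Theorem 4.1, it remains to realize a given $Y\in\mathcal A^{n-1}$. Write $Y$ as a limit of smooth spheres $Y_i$ as in the definition of $\mathcal A^{n-1}$. After shrinking them slightly, we may assume that their curvature operators are $>1$. Let $(M_i,g_i,f_i)$ be Deruelle's solitons, with critical points $p_i$.

Their asymptotic volume ratios are bounded away from zero, so their curvatures are uniformly bounded. Thus they have uniformly bounded geometry, and $F_i(p_i)=R_i(p_i)\le C$. A subsequence converges smoothly, in the pointed sense, to a gradient expanding soliton $(M,g,f)$ with nonnegative curvature operator and critical point $p$. By (2.10), $(M_i,tg_i,p_i)$ is $C\sqrt t$-close to $C(Y_i)$ in the pointed Gromov-Hausdorff sense, with $C$ independent of $i$. Letting $i\to\infty$ and then $t\to0$ shows that the link of $M$ is $Y$.
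\end{proof}

\begin{proof}[Proof of Theorem 1.1]
By Theorem 3.1, the sectional curvature is nonnegative, and in dimension three so is the curvature operator. By Section 2, the curvature is bounded, $M^3$ is diffeomorphic to $\mathbb R^3$, and the link is an Alexandrov 2-sphere of curvature $\ge1$. Conversely, every such Alexandrov sphere is a Gromov-Hausdorff limit of smooth metrics on $S^2$ with Gauss curvature $\ge1$; see \cite{Al, IRV}. The limit is 2-dimensional, so the areas stay away from zero and it belongs to $\mathcal A^2$. The bijection now follows from Theorem 1.2.
\end{proof}

\section{The proof of Theorem 1.3}

We apply Proposition 3.1 to the function $|Rm|+|Ric|^2$ of \cite{MW, CaoCui}, after subtracting a large multiple of $R$. A subtraction of this kind was used for steady solitons by Chan \cite{Chan1}.

\begin{theorem}
Let $(M^4,g_{ij},f)$ be a complete gradient expanding soliton with $Ric\ge0$. Then $|Rm|\le CR$ on $M^4$ for some constant $C>0$.
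\end{theorem}

\begin{proof}
If $R$ vanishes somewhere, then $Ric\equiv0$ by (2.3) and the strong maximum principle. In that case $\nabla^2F=g/2$, and $M$ is flat. So assume that $R>0$.

By (2.8), $F$ is proper and $|Ric|\le R\le R(p)$. Chan \cite{Chan2} proved that a 4-dimensional gradient expanding soliton with bounded scalar curvature and proper potential has bounded curvature. Thus $|Rm|\le C$. By (2.1) and (2.7), outside a compact set,
$$|Rm|\le A_0|Ric|+\frac{2A_0|\nabla Ric|}{\sqrt{1+F}}. \eqno(5.1)$$
Combining (5.1) with (2.4), we find that $u=|Rm|+|Ric|^2$ satisfies
$$Lu\ge\Big(2-\frac C{1+F}\Big)|\nabla Ric|^2-C|Ric|^2\ge-C_1|Ric|^2$$
outside a larger compact set $\Omega$.

Choose $A\ge C_1+A_0+R(p)$ so large that $u<AR$ on $\Omega$, and let $w=\max\{u-AR,0\}$. Then $w$ is bounded, and $Lw\ge0$ on $M$ by (2.3). Since $Ric$ is bounded, (5.1) gives
$$w\le\frac{2A_0|\nabla Ric|}{\sqrt{1+F}}\le C\sqrt{\frac J{1+F}}.$$
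By Proposition 3.1, $w\equiv0$. Hence $|Rm|\le AR$.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
The estimate is Theorem 5.1. If the sectional curvature is nonnegative, then the link belongs to $\mathcal A^3$ by Proposition 2.1. By Theorem 1.2, some soliton with nonnegative curvature operator has the same link, and it is isometric to $(M^4,g_{ij},f)$.
\end{proof}

\end{document}
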